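\documentclass[letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}

\title{The inviscid limit below analytic regularity\\ for viscosity-independent data, via concavity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the short-time inviscid limit, and the validity of the Prandtl expansion, for the two-dimensional Navier-Stokes equations with the no-slip condition and for initial data that are independent of the viscosity and only of Gevrey class $s<\frac32$. The data satisfy an open sign condition on the initial pressure gradient at the wall. This covers unforced flows with a mirror symmetry, and flows without symmetry driven by a constant pressure gradient. The proof adapts the concavity method used by G\'erard-Varet, Iyer and Maekawa for the Triple-Deck system to a boundary layer that starts from zero thickness and whose curvature may change sign along the wall.
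\end{abstract}

\section{Introduction}

We study the limit $\nu\to0$ of the Navier-Stokes equations in $\T\times\R_+$, where $\T=\R/2\pi\mathbb Z$:
\begin{subequations}\label{NS}
\begin{align}
&\p_tu^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu-\nu\Delta u^\nu=Ge_1,\qquad \nabla\cdot u^\nu=0,\\
&u^\nu|_{y=0}=0,\qquad u^\nu|_{t=0}=u_0 .
\end{align}
\end{subequations}
The pressure is periodic in $x$, and the constant $G\in\R$ is a mean pressure gradient, possibly zero. The datum $u_0$ does not depend on $\nu$, and $u^\nu$ is the unique solution such that $u^\nu-Gte_1$ has finite energy. Let $(u^E,p^E)$ be the corresponding Euler solution, with $u^E_2|_{y=0}=0$. We set
\begin{equation}
U=u^E_1|_{y=0},\qquad g=G-\p_xp^E|_{y=0}=\p_tU+U\p_xU,\qquad g_0=g|_{t=0}.
\end{equation}
According to Prandtl, $u^\nu$ should be close to $u^E$ outside a layer $y=\sqrt\nu\,Y$, in which $u_1^\nu$ should be close to the solution of
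\begin{equation}\label{Pr}
\p_tu^P+u^P\p_xu^P-\Big(\int_0^Y\p_xu^P\Big)\p_Yu^P-\p_Y^2u^P=g,\qquad u^P|_{Y=0}=0,\qquad u^P|_{Y=\infty}=U .
\end{equation}

For general smooth data it is not known whether $u^\nu\to u^E$, even for a short time; see \cite{Kato,CKV} for conditional criteria. Convergence was proved for analytic data by Sammartino and Caflisch \cite{SC}, see also \cite{WWZ,NN}. It was extended to vorticities supported away from the wall \cite{Mae1}, and to data that are analytic only near the wall \cite{KVW}. Leaving aside parallel and circular flows, every unconditional result that we know of for a fixed datum requires analyticity, at least tangentially near the wall. The obstruction is that boundary layers with inflexion points may amplify the frequency $k$ like $e^{c|k|t}$ \cite{Gre}.

Concave layers are only subject to the weaker Tollmien-Schlichting growth $e^{c|k|^{2/3}t}$ \cite{GGN}. Their Gevrey stability was proved for shear flows in \cite{GMM1,CWZ,Mae2}. The closest result to ours is that of G\'erard-Varet, Maekawa and Masmoudi \cite{GMM2}: a given $x$-dependent expansion, concave in $Y$ and with remainder $O(\nu^{11/4})$, is stable under Gevrey-$\frac32$ perturbations of size $\nu^{9/4}$. In these works the non-analytic perturbation vanishes with $\nu$, and no concave expansion is constructed from a fixed non-analytic datum. Moreover, when $G=0$, the function $\p_Y^2u^P|_{Y=0}=\p_xp^E|_{y=0}$ has zero mean. So the layer of an unforced periodic flow is never concave, unless the wall pressure is constant.

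We will assume that the datum satisfies one of the following two conditions.
\begin{itemize}
\item[(H1)] The function $g_0$ has no zero on $\T$.
\item[(H2)] $G=0$, the component $u_{0,1}$ is odd in $x$, the component $u_{0,2}$ is even in $x$, and the smooth function $g_0(x)/\sin x$ has no zero on $\T$.
\end{itemize}
Our result is the following.

\begin{theorem}\label{thm}
Let $1<s<\frac32$. Let $u_0$ be a divergence-free field such that $u_0|_{y=0}=0$ and, for some $C,L>0$,
$$\|\p^\alpha u_0\|_{L^2(\T\times\R_+)}\le CL^{|\alpha|}|\alpha|!^s\qquad\text{for all }\alpha\in\mathbb N^2 .$$
Assume (H1) or (H2). Then there exist $T,C,\nu_0>0$ and a solution $u^P=U+a(t,x,Y/\sqrt t)$ of \eqref{Pr}, with $|a(t,x,z)|\le Cte^{-z^2/C}$, such that for all $\nu\le\nu_0$ and $0<t\le T$,
\begin{equation}
\|u^\nu(t)-u^E(t)\|_{L^2}\le C\nu^{\frac14},\qquad
\Big\|u^\nu(t)-u^E(t)-a\Big(t,x,\frac{y}{\sqrt{\nu t}}\Big)e_1\Big\|_{L^\infty}\le C\nu^{\frac12}.
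\end{equation}
\end{theorem}

\begin{remark}
Both conditions are open for the $H^4$ topology, the second one among symmetric data. They are therefore preserved by adding small non-analytic fields near the wall, of size independent of $\nu$. Any $u_0$ satisfies (H1) if $|G|$ is large. As regards (H2), solving the Neumann problem for the pressure gives, for $k\ge1$,
$$\int_\T e^{-ikx}p^E(0,x,0)\,dx=-k\iint e^{-ikx-ky}(u_{0,1}-iu_{0,2})^2\,dx\,dy .$$
Take a small vortex dipole, symmetric about $x=0$, with $\iint(u_{0,1}^2-u_{0,2}^2)\ne0$, and place it at a large height. The mode $k=1$ is then nonzero and dominates all the others, so that (H2) holds.
\end{remark}

\begin{remark}
The Tollmien-Schlichting growth suggests that the exponent $\frac32$ cannot be exceeded. We do not prove this, and we do not treat the endpoint $s=\frac32$.
\end{remark}

The main idea comes from the work of G\'erard-Varet, Iyer and Maekawa \cite{GIM} on the Triple-Deck system, itself based on \cite{GMM2}. There, the vorticity is estimated with the weight $-1/U_s''$, regularized in a frequency-dependent way. The wall is handled by a boundary layer part, which solves a heat-type equation with prescribed mean and has a small double primitive. Gevrey regularity makes the feedback between the two parts small. We keep these ingredients, with two changes. First, we factor the curvature of the layer as $-\sigma(x)W$, with $W>0$ and $\sigma=\pm1$ or $\pm\sin x$, and we put only $W$ in the weight. This allows the curvature to change sign. Second, our layer is born at $t=0$ and depends on $x$, so we replace the iteration on the Fourier-Laplace side by two coupled energy estimates.

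\section{Outline of the proof}

\subsection{Outer and inner classes}

We set
$$\theta=\ln t,\qquad \delta=\sqrt{\nu t},\qquad z=y/\delta,\qquad \cA f=\frac1z\int_0^zf\,dz' .$$
On functions of $(t,x,z)$ we use the vector fields $Z=(Z_0,Z_1,Z_2)=(\p_\theta,\p_x,z\p_z)$. They commute with each other and with $\cA$. Functions may depend on $\nu\in(0,1]$, but constants may not. The time $T\le1$ will be decreased finitely many times.

A smooth function $f(t,x,y)$, $0<t\le T$, belongs to the \emph{outer class} $\cO$ if, for some $C,L$ and all $\alpha$,
$$\|(t\p_t)^{\alpha_0}\p_x^{\alpha_1}\p_y^{\alpha_2}f(t)\|_{L^2}\le CL^{|\alpha|}|\alpha|!^s .$$
A smooth function $f(t,x,z)$ belongs to the \emph{inner class} $\cI$ if for each $k\ge0$ there are $C,L,\kappa>0$ such that
$$|Z^\alpha\p_z^kf|\le CL^{|\alpha|}|\alpha|!^se^{-\kappa z^2}\qquad\text{for all }\alpha .$$

The Leibniz rule will always be combined with $\sum_{|\beta|=l}\binom\alpha\beta=\binom jl$, where $j=|\alpha|$, and with
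\begin{equation}\label{comb}
\sum_{l=0}^j\binom jl^{1-s}\le C,\qquad
\binom jl^{1-s}(j-l+1)^s\le\begin{cases}j,&1\le l\le j,\\ 2j^{2-s},&2\le l\le j.\end{cases}
\end{equation}
The first bound follows from $\binom jl\ge\binom j{l_0}$ for $l_0\le l\le j-l_0$, with $l_0(s-1)\ge1$. The others follow from $\binom jl\ge j-l+1$ and $\binom jl\ge\frac12(j-l+1)^2$ respectively.

Both classes are algebras, stable under spatial derivatives, under $t\p_t$, and under multiplication by $\sqrt t$. The class $\cI$ is stable under $\int_z^\infty$, and under multiplication by $z$, by $\cA\cI$, and by traces of $\cO$. Finally, if $f\in\cO$ and $b\in\cI$, then
\begin{equation}\label{mixed}
fb,\quad \delta^{-1}(f-f|_{y=0})\,b\ \in\ \cI+\delta^n\cO\qquad\text{for every }n .
\end{equation}
To see this, split $f$ with a Gevrey cut-off in $y$. The piece supported in $y\le2$ gives an inner function. On $y\ge1$, the Gevrey bounds for $y\p_y=Z_2$ imply those for $\p_y$, with a factor $e^{-c/\delta^2}$.

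\subsection{The approximate solution}

In the variables $(\theta,x,z)$, equation \eqref{Pr} reads
\begin{equation}\label{Prz}
\mathcal F(u):=\cH u+t\big(uu_x-\cA[u_x]Z_2u-g\big)=0,\qquad \cH:=\p_\theta-\tfrac z2\p_z-\p_z^2 .
\end{equation}
We choose $\sigma=\pm1$ under (H1) and $\sigma=\pm\sin x$ under (H2), in such a way that $g_0/\sigma>0$.

\begin{pro}\label{pro:P}
There exists $a\in t\cI$, independent of $\nu$, such that $u^P=U+a$ solves \eqref{Prz} and vanishes at $z=0$. The functions
$$\Phi:=\frac{u^P}{t\sigma},\qquad W:=-\p_z^2\Phi$$
are smooth, $\Phi$, $Z\Phi$ and $\p_z\Phi$ are bounded, and for some $c_0,\kappa>0$,
\begin{equation}\label{conc}
c_0e^{-z^2/3}\le W\le Ce^{-\kappa z^2},\qquad |ZW|\le Ce^{-\kappa z^2}\sqrt W .
\end{equation}
\end{pro}

\begin{pro}\label{pro:V}
For every $N\ge1$ there is a divergence-free field $V=V^o+V^i$, vanishing at $y=0$, with
\begin{equation}\label{structure}
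V^o\in u^E+t\sqrt\nu\,\cO,\qquad V^i=\Big(b,\ \delta\int_z^\infty\p_xb\Big),\qquad b\in a+t\sqrt\nu\,\cI,
\end{equation}
such that, for some periodic pressure $P$,
\begin{equation}
r:=\p_tV+V\cdot\nabla V+\nabla P-\nu\Delta V-Ge_1\in\sqrt\nu\,\delta^{N-1}(\cO+\cI e_1).
\end{equation}
\end{pro}

These propositions are proved in Sections \ref{sec:profiles} and \ref{sec:V}.

\subsection{Gevrey stability estimate}

The difference $w=u^\nu-V$ is divergence-free, vanishes at $t=0$ and at $y=0$, and solves
\begin{equation}\label{eqw}
\p_tw+V\cdot\nabla w+w\cdot\nabla V+w\cdot\nabla w+\nabla\pi-\nu\Delta w=-r .
\end{equation}

\begin{pro}\label{pro:S}
If $N$ is large enough, there exist $T,C,\nu_0>0$ such that, for $\nu\le\nu_0$,
$$\sup_{t\le T}\|w(t)\|_{L^2\cap L^\infty}\le C\nu^{\frac N2-3}.$$
\end{pro}

Let $\omega=\p_yw_1-\p_xw_2$ and $\Omega=\p_yV_1-\p_xV_2$. There are two singular terms: $w_2\p_yV_1$ in the equation for $w$, and $w_2\p_y\Omega$ in the equation for $\omega$. We make them cancel by means of the identity
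\begin{equation}\label{cancel}
\iint B\,w_2\,\omega=-\iint B_y\,w_1w_2+\frac12\iint B_x\,(w_2^2-w_1^2),
\end{equation}
which holds for any Lipschitz function $B$. Such cancellations go back to \cite{Arn,Bre}. The last integral is controlled by the kinetic energy, so $B$ is free to change sign in $x$.

The cancellation is incomplete in a thin sublayer, where our weight must vanish in order to avoid boundary terms. The velocity in this sublayer is estimated through a heat equation. These two estimates occupy Section \ref{sec:energy}, and are combined in Section \ref{sec:end}.

\section{Construction of the Euler and Prandtl profiles}\label{sec:profiles}

\subsection{Euler part}

Gevrey regularity for the Euler equations is classical \cite{KV}. We include a proof of the version that we need. Let $\mathbb P$ be the Leray projector.

\begin{lem}\label{lem:E}
(i) The fields $u^E-Gte_1$, $\p_tu^E-Ge_1$ and $\p_t^2u^E$ belong to $\cO$.

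(ii) If $\gamma\ge1$ and $f\in t^{\gamma-1}\cO$, the solution of $\p_tw+\mathbb P(u^E\cdot\nabla w+w\cdot\nabla u^E)=\mathbb Pf$, $w|_{t=0}=0$, belongs to $t^\gamma\cO$.
\end{lem}

\begin{proof}
Let $|f|_j=\max_{|\alpha|=j}2^{-\alpha_2}\|\p_x^{\alpha_1}\p_y^{\alpha_2}f\|_{H^2}$. A divergence-free field $w$, tangent to the wall, with vorticity $\omega$, satisfies $\|\nabla w\|_{H^2}\lesssim\|\omega\|_{H^2}$ and
\begin{equation}\label{dyw}
\p_yw=(\omega+\p_xw_2,\ -\p_xw_1).
\end{equation}
Hence $|w|_j\lesssim|\omega|_{j-1}$ for $j\ge1$, and $|\mathbb Pf|_j\lesssim|f|_j$ for $j\ge0$.

In case (i), put $w=u^E-Gte_1$ and $\gamma=0$. In both cases $w$ exists in every $H^k$. Set $n_j=(\tau e^{-Kt})^j|\omega|_j/j!^s$ and $n_j^*=\max_{i\le j}n_i$, with $\tau$ small and $KT\le1$. We apply $\p^\alpha$ to the vorticity equation, and use the $H^2$ transport estimate together with \eqref{comb}. In case (i) we also use $\binom jl\le j\binom j{l-1}$. This gives, in the two cases respectively,
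$$\dot n_j+Kjn_j\le C(j+1)(n_j^*)^2,\qquad \dot n_j+Kjn_j\le C(j+1)\big(n_j^*+\|w\|_{L^2}\big)+Ct^{\gamma-1}.$$
The energy estimate gives $\|w\|_{L^2}\lesssim t^\gamma$. For $K$ large and $T$ small, we infer $n_j\lesssim t^\gamma$ uniformly in $j$.

Next, we claim that $|(t\p_t)^nw|_j\le At^\gamma L_0^nL^j(n+j)!^s$ for suitable $A,L,L_0$. The case $n=0$ has just been proved. Assume the claim up to order $n$, and apply $(t\p_t)^n$ to the equation multiplied by $t$. As
$$\sum_{l}\binom{n+j}l\,l!^s(n+j-l+1)!^s\le C(n+j+1)!^s,$$
we obtain the claim at order $n+1$ as soon as $L_0\ge C(A,L)$. Finally, $\p_tu^E-Ge_1=-\mathbb P(u^E\cdot\nabla u^E)$ and its time derivative belong to $\cO$, because $\cO$ is an algebra stable under $\nabla$ and $\mathbb P$.
\end{proof}

Since $U|_{t=0}=0$, we have $U/t=\int_0^1\p_tU(\varsigma t)\,d\varsigma$. Thus $U/t$ and $\p_t(U/t)$ are traces of functions of $\cO$, up to constants, and $U/t\to g_0$ as $t\to0$.

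\subsection{The linearized Prandtl equation}

Let $0<\kappa\le\frac1{32}$, and let $\tau>0$ be so small that $|Z^\alpha(U/t)|\le C(4\tau)^{-|\alpha|}|\alpha|!^s$. For $\rho\in[1,2]$ we define
$$\|f\|_\rho=\sup_{\alpha,t,x,z}\frac{(\rho\tau e^{-t})^{|\alpha|}}{|\alpha|!^s}\,e^{\rho\kappa z^2}|Z^\alpha f| .$$
We denote by $[a]_\rho$ the sum, over $k=0,1,2$, of the same supremum for $t^{-1}\p_z^ka$, with the extra factor $(1+|\alpha|)^6(1+z)$. Passing from $\rho$ to $\rho'<\rho$ absorbs any fixed power of $z$ or $|\alpha|$, and any fixed number of $Z$-derivatives, at the cost $C(\rho-\rho')^{-C}$.

The linearization of $\mathcal F$ at $u$ is
$$\mathcal P_ub=\mathcal Lb+tu_xb-tu_z\int_0^zb_x,\qquad \mathcal L:=\cH+t\big(uZ_1-\cA[u_x]Z_2\big).$$

\begin{lem}\label{lem:LP}
Let $\tau$ be small, $\gamma\ge1$, and $u=U+a$ with $[a]_\rho\le A$. If $T\le T_0(A,\tau,\kappa,\gamma)$, then for $1\le\rho'<\rho$ the problem $\mathcal P_ub=f$, $b|_{z=0}=0$, has a solution such that
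$$\sum_{k\le2}\|t^{-\gamma}\p_z^kb\|_{\rho'}\le C(\rho-\rho')^{-C}\|t^{-\gamma}f\|_\rho .$$
If moreover $a\in t\cI$ and $f\in t^\gamma\cI$, then $b\in t^\gamma\cI$.
\end{lem}

\begin{proof}
\emph{Step 1: Change of unknown.} We use the auxiliary unknown of \cite{DG,LMY}. We look for $b=\phi-u_z\eta$, where $\eta=\int_0^z\xi$ and
\begin{subequations}\label{aux}
\begin{align}
\mathcal L\phi&=f+z(\mathcal Lu_z)\cA\xi-2u_{zz}\xi-tu_x(\phi-zu_z\cA\xi),&\phi|_{z=0}&=0,\label{aux1}\\
(\mathcal L-\tfrac12)\xi&=-t\phi_x+tu_x\xi+tzu_{xz}\cA\xi,&\xi_z|_{z=0}&=0.\label{aux2}
\end{align}
\end{subequations}
Indeed, \eqref{aux2} says that $\mathcal L\eta+t\int_0^zb_x$ has zero $z$-derivative and vanishes at $z=0$. Hence it is zero, and
$$\mathcal P_ub=\mathcal L\phi-(\mathcal Lu_z)\eta+2u_{zz}\xi+tu_xb,$$
which equals $f$ by \eqref{aux1}.

Each coefficient on the right of \eqref{aux}, other than that of $\phi_x$, is $t$ times a function whose $Z^\beta$-derivative is bounded by $C(A)(\rho\tau e^{-t})^{-l}l!^s(1+l)^{-4}$, where $l=|\beta|$. The coefficients of $\cA\xi$ have the additional factor $e^{-\rho\kappa z^2}$.

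\emph{Step 2: A scalar estimate.} Let $\bar\rho=\frac12(\rho+\rho')$, $\bar\kappa=\bar\rho\kappa\le\frac1{16}$ and $t_1\le T$. For $e\in\{0,\frac s2\}$ and $j=|\alpha|$, set
$$N_e^\pm(\varphi)=\sup_\alpha\frac1{(j+1)^e}\Big\|\frac{(\bar\rho\tau e^{-t})^j}{j!^s}(1+jt)^{\pm\frac12}\,t^{\frac14-\gamma}e^{\bar\kappa z^2}Z^\alpha\varphi\Big\|_{L^2(d\theta\,dx\,dz;\ t<t_1)} .$$
Let $(\mathcal L-\epsilon)\varphi=\tilde f$, with $\epsilon\in\{0,\frac12\}$ and either boundary condition. We claim that
\begin{equation}\label{scalar}
N_e^+(\varphi)+N_e'(\varphi)\le CN_e^-(\tilde f),
\end{equation}
where $N'_e$ is defined with $\p_zZ^\alpha\varphi$ and without the factor $(1+jt)^{\pm1/2}$.

To prove it, apply $Z^\alpha$ and test with $\psi=Z^\alpha\varphi$. In $L^2(e^{2\bar\kappa z^2}dx\,dz)$ we have
$$(\cH\psi,\psi)=\frac12\frac d{d\theta}\|\psi\|^2+\|\psi_z\|^2+\big(\tfrac14-2\bar\kappa\big)\|\psi\|^2+(\bar\kappa-8\bar\kappa^2)\|z\psi\|^2 .$$
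The time weights, together with $-\epsilon$, add a damping of at least $jt+\frac14$. The transport terms contribute $O(t^2)(\|\psi\|^2+\bar\kappa\|z\psi\|^2)$. By \eqref{comb}, their commutators with $Z^\alpha$ involve derivatives of order $j-l+1$, with coefficients $Ct^2j(1+l)^{-4}$. All these terms are absorbed for $T$ small.

For the diffusion we use $Z_2^j\p_z^2=\p_z^2(Z_2-2)^j$. We integrate the commutator by parts. There is no boundary term, since $\psi|_{z=0}=0$ when $\alpha_2\ge1$. The result is at most $\sum_{l\ge1}(4\tau)^l$ times the dissipation, and is absorbed for $\tau$ small. This proves \eqref{scalar}.

Only derivatives of order at most $j$ enter the estimate at order $j$. Solvability in this class follows by cutting off the source near $t=0$ and adding a vanishing diffusion in $x$, neither of which affects the estimate.

\emph{Step 3: Conclusion.} We have $t(j+1)^{s/2}\le T^{1-s/2}(1+jt)$. By the Leibniz rule and Hardy's inequality for $\cA$, the right sides of \eqref{aux1} (without $f$) and \eqref{aux2} are bounded, in $N_0^-$ and $N_{s/2}^-$ respectively, by
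$$CT^{1-s/2}\big(N_0^+(\phi)+N_{s/2}^+(\xi)\big).$$
Thus \eqref{aux} is solved by contraction for $T$ small. Moreover,
$$N_0^-(f)\le C(\rho-\rho')^{-C}t_1^{1/4}\|t^{-\gamma}f\|_\rho .$$
Sobolev embedding on $\{t_1/e\le t\le t_1\}$ now yields the pointwise bounds on $\phi$ and $\xi$, hence on $b$. The equation expresses $b_{zz}$ through $f$ and $Z$-derivatives of $b$. This bounds $b_{zz}$, and then $b_z=-\int_z^\infty b_{zz}$. Differentiating the same relation gives the higher normal derivatives by induction.
\end{proof}

\subsection{Proof of Proposition \ref{pro:P}}

\emph{Step 1: Existence.} Let $F$ be the decaying solution of $F''=\operatorname{erfc}(z/2)$. Then $F\in\cI$, $F(0)=1$ and $\cH(tF)=0$. The function $u^{(0)}=U(1-F)$ satisfies
$$\mathcal F(u^{(0)})=-t^2\p_t(U/t)F+t\big(u^{(0)}u^{(0)}_x-UU_x-\cA[u^{(0)}_x]Z_2u^{(0)}\big)\in t^2\cI .$$
We use Newton's scheme, as in \cite{Mos}: $u^{(n+1)}=u^{(n)}+b_n$, where $\mathcal P_{u^{(n)}}b_n=-\mathcal F(u^{(n)})$. Then
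$$\mathcal F(u^{(n+1)})=t\big(b_n\p_xb_n-\cA[\p_xb_n]Z_2b_n\big).$$
Let $\rho_n=1+2^{-n}$, $e_n=\|t^{-2}\mathcal F(u^{(n)})\|_{\rho_n}$ and $A=[UF]_2+1$. For $\kappa,\tau$ small, $e_0$ and $A$ are finite. As long as $[u^{(n)}-U]_{\rho_n}\le A$, Lemma \ref{lem:LP} with $\gamma=2$ gives
$$e_{n+1}\le T^3C^{n+1}e_n^2,\qquad [b_n]_{\rho_{n+1}}\le TC^{n+1}e_n .$$
For $T$ small, $e_n\lesssim2^{-2^n}$ and $\sum_n[b_n]_{\rho_{n+1}}\le1$. Hence the scheme converges. Recovering the higher normal derivatives from the equation, we obtain a solution
$$u^P\in U(1-F)+t^2\cI .$$
Under (H2), $U$ and $g$ are odd in $x$, and we may replace each $b_n$ by its odd part. Then $u^P$ vanishes at $x=0$ and $x=\pi$, so that $\Phi$ is smooth. In both cases,
\begin{equation}\label{Wexp}
W=\frac{g_0}\sigma\operatorname{erfc}(z/2)+O(te^{-\kappa z^2}),\qquad |Z^\alpha W|\le Ce^{-\kappa z^2}\quad\text{for }|\alpha|\le2 .
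\end{equation}

\emph{Step 2: Concavity.} Write $u=u^P$. Differentiating \eqref{Prz} in $z$, we find
$$(\mathcal L+\tfrac12)\frac{u_z}t=0,\qquad \mathcal LW+t\Big(\frac{u\sigma'}\sigma-u_x\Big)W=\frac{u_zu_{xz}}\sigma .$$
We also have
$$\mathcal Le^{-\beta z^2}=\big(\beta(1-4\beta)z^2+2\beta+O(t^2z^2)\big)e^{-\beta z^2}.$$
For $\beta=\frac15$ and $T$ small, this is positive. As $u_z/t$ is bounded, the maximum principle on $-\infty<\theta\le\ln T$ gives $|u_z|\le Cte^{-z^2/5}$. Interpolating with the bound on $\p_x^6u_z$, we get $|u_{xz}|\le Cte^{-z^2/6}$. Therefore $|u_zu_{xz}/\sigma|\le Ct^2e^{-z^2/3}$.

Choose $c_0>0$ such that $\frac{g_0}\sigma\operatorname{erfc}(z/2)\ge2c_0e^{-z^2/3}$, and let $\varphi=W-c_0e^{-z^2/3}$. By \eqref{Wexp}, $\varphi\ge-Ct$ everywhere, and $\varphi\ge0$ on $z\le3$ for $T$ small. On $z\ge3$, the formula above with $\beta=\frac13$ gives
$$\mathcal L\varphi+O(t^2)\varphi\ge\Big(\frac{c_0}{27}-Ct^2\Big)z^2e^{-z^2/3}\ge0 .$$
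We apply the maximum principle from a time $t'$ and let $t'\to0$. This gives $\varphi\ge0$.

Finally, a nonnegative function on $[-1,1]$ satisfies Glaeser's inequality $|f'(0)|^2\le Cf(0)\|f\|_{C^2}$. We apply it to $W$ in each of the variables $\theta$, $x$, $\ln z$. After decreasing $T$ and $\kappa$, this gives the last bound in \eqref{conc}.\qed

\section{Construction of the approximate solution}\label{sec:V}

We prove Proposition \ref{pro:V} by induction on $N$. For an inner function $b$, let $\bar b=\int_0^\infty b\,dz$ and $\zeta(y)=(1+y)e^{-y}$. We define
$$\mathbf v[b]=\mathbf v^i[b]+\mathbf v^o[b],\qquad \mathbf v^i[b]=\Big(b,\ \delta\int_z^\infty b_x\Big),\qquad \mathbf v^o[b]=\delta\big(\zeta'\bar b,\ -\zeta\bar b_x\big).$$
Both parts are divergence-free, and $\mathbf v[b]=(b,0)$ at the wall. We split the residual of $V=V^o+V^i$ into
$$r^o=\p_tV^o+V^o\cdot\nabla V^o-\nu\Delta V^o-Ge_1,\qquad r^i=\p_tV^i+V\cdot\nabla V^i+V^i\cdot\nabla V^o-\nu\Delta V^i .$$

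Three facts will be used repeatedly.
\begin{itemize}
\item Modulo a gradient, an inner field $(f_1,f_2)$ equals $(f_1+\delta\int_z^\infty\p_xf_2,\,0)$. So second components gain a factor $\delta$.
\item If $V$ is divergence-free and $V_2|_{y=0}=0$, then $V_2\p_y=-\cA[\p_xV_1]Z_2$.
\item By \eqref{mixed}, an outer factor in $r^i$ may be replaced by its trace, at the cost of a factor $\delta$. The terms in $\delta^n\cO$ that \eqref{mixed} produces are moved to $r^o$.
\end{itemize}

For $N=1$ we take $V=u^E+\mathbf v[a]$. As $\mathbf v^o[a]\in t\delta\cO$, we have $r^o\in\sqrt\nu\,\cO$ modulo a gradient. The first component of $r^i$ is $t^{-1}\mathcal F(u^P)=0$ up to $\delta\cI$, and the second one is in $\cI$. This settles the case $N=1$.

Now assume that $r\in\frac\varepsilon t(\cO+\cI e_1)$, where $\varepsilon=t\sqrt\nu\,\delta^{N-1}$. Note that $\varepsilon=\nu^{N/2}t^\gamma$ with $\gamma=\frac{N+1}2\ge1$.

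We first add to $V^o$ the field $v\in\varepsilon\cO$ given by Lemma \ref{lem:E}(ii), which cancels the outer residual. The new outer terms are $\nu\Delta v$ and products of $v$ with $V^o-u^E$ or with itself. They lie in $\frac{\delta\varepsilon}t\cO$, because $\nu$ and $t\sqrt\nu$ are at most $\delta/t$. The new inner terms $v\cdot\nabla V^i+V^i\cdot\nabla v$ lie in $\varepsilon\cI$, because $v_2$ vanishes at the wall. The inner residual is therefore $fe_1$ with $f\in\frac\varepsilon t\cI$, and the velocity at the wall is $(v_1|_{y=0},0)$.

We then solve
$$\mathcal P_{u^P}b'=-tf,\qquad b'|_{z=0}=-v_1|_{y=0}.$$
Lifting the boundary value with $F$ and using Lemma \ref{lem:LP} with $\kappa,\tau$ small, we obtain $b'\in\varepsilon\cI$. Adding $\mathbf v[b']$ restores the no-slip condition.

As $\mathbf v^o[b']\in\delta\varepsilon\cO$, the outer residual stays in $\frac{\delta\varepsilon}t\cO$. The first component of $r^i$ changes by $t^{-1}\mathcal P_{u^P}b'=-f$, up to $\nu\p_x^2b'$ and up to terms in $\varepsilon\cI$ multiplied by $\delta$ or $t\sqrt\nu$. The second component changes by an element of $\frac\varepsilon t\cI$. Hence the new residual belongs to $\frac{\delta\varepsilon}t(\cO+\cI e_1)$, and \eqref{structure} is preserved.\qed

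\section{Hydrostatic and boundary layer estimates}\label{sec:energy}

\subsection{Setting}

In this section, $w$ solves \eqref{eqw} with $r$ multiplied by a smooth function of time, with values in $[0,1]$, that vanishes near $t=0$. Then $w$ vanishes near $t=0$ and belongs to every Sobolev space. Our bounds will not depend on the cut-off. We write $\|\cdot\|$ for the norm of $L^2(\T\times\R_+)$.

As in \cite{GMM2}, we use conormal derivatives, up to an order comparable to $\nu^{-1/2}$. Let
$$\chi=\tfrac12(1-e^{-y}),\qquad X_1=\p_x,\qquad X_2=\chi\p_y,\qquad j_*=\lceil\nu^{-1/2}\rceil .$$
One checks that $|X_2^l\chi|\le C^ll!\,\chi$ and that
\begin{equation}\label{commy}
X_2^j\p_y=\sum_{l=0}^j\binom jlc_l\,\p_yX_2^{j-l},\qquad c_0=1,\qquad c_l=(-\tfrac12)^le^{-y}\quad(l\ge1).
\end{equation}
The field $X_2$ is an analytic multiple of $\p_y$, and also of $Z_2$. Hence outer and inner functions satisfy Gevrey bounds for $X$.

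From now on we replace $s$ by a slightly larger number, still less than $\frac32$, so that these bounds hold with $L=1$. We write $f=O(1)$ if $|X^\beta f|\le C|\beta|!^s$ for all $\beta$. We write $f=O_z(1)$ if the bound holds with the extra factor $(1+z)^{-2}$. By \eqref{structure},
\begin{equation}\label{bg}
\begin{aligned}
&V_1,\ V_2/\chi,\ \p_xV=O(1),&&\p_yV_1=\tfrac t\delta\,\sigma\Phi_z+O(1),\qquad \sigma\Phi_z,\ \sigma W=O_z(1),\\
&\p_x\Omega=\tfrac t\delta O_z(1)+O(1),\qquad&&\p_y\Omega=-\tfrac t{\delta^2}\,\sigma W+\tfrac1\delta O_z(1)+O(1).
\end{aligned}
\end{equation}
In each of these bounds, the contribution of $V-u^E-\mathbf v[a]$ carries a spare factor $\sqrt t$. So for $T\le T(N)$, \emph{the constants in \eqref{bg} do not depend on $N$}. The same is true of all the constants in this section, which are also independent of $\nu$, of $j$, and of the parameter $K$ below.

Let $\tau>0$ be small and $K\ge2$ be large, with $KT\le1$. For $|\alpha|=j\le2j_*$ we set
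$$M_j=\frac{\tau^j}{j!^s}\,e^{-Kjt}\,t^{-K},\qquad f_\alpha=M_jX^\alpha f,\qquad f_j=f_{(j,0)} .$$
We call $j$ the level, and we attach to it the quantities
$$J=1+jt,\qquad h=J^{-s/3},\qquad \lambda=J^{1-s},\qquad H=\delta h,\qquad k=(j+1)^s .$$
Then $\dot M_j=-\frac{KJ}tM_j$ and $M_j\lesssim kM_{j+1}$. Since $s<\frac32$ and $t(j+1)\le J\le j+1\le5\nu^{-1/2}$, we have
\begin{equation}\label{num}
J^{-1/2}\le h\le\lambda,\qquad t\lambda k\le\frac Jt,\qquad t^2h^3k\le T^{2-s},\qquad kH\le5T^{\frac32-s}.
\end{equation}

\subsection{The weight}

Fix an integer $n$ with $\frac{2s}3\le1-\frac1n$. Let $\mu_0$ be smooth and nondecreasing, with $\mu_0(\varsigma)=\varsigma^{2n}$ near $0$ and $\mu_0=1$ on $[1,\infty)$. With $c\in(0,1)$ and $\Phi_*=1+\sup|\Phi|$, we define
\begin{equation}
\mu=\mu_0\Big(\frac zh\Big)+cz^2\Big(1-\mu_0\Big(\frac zh\Big)\Big),\qquad \varrho=\frac{\lambda^2}{(1+z)^2}+\delta^2,\qquad m_j=\delta^2\,\frac{(\Phi_*-\Phi)\,\mu}{W+\varrho}.
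\end{equation}
The term $\varrho$ is the analogue of the regularizations used in \cite{GIM,GMM2}. The factor $\mu$ equals $1$ outside the sublayer $z\le h$.

\begin{lem}\label{lem:m}
One can fix $c$ so that, for some $p>0$,
\begin{gather}
\chi^2+\delta^2\mu\lesssim m_j\lesssim\min\Big(1,\ \frac{\delta^2(1+z)^2}{\lambda^2},\ \frac{\delta^2}W,\ \frac{\chi^2}{h^2}\Big),\qquad m_j\lesssim(1+l)^pm_{j-l},\label{m1}\\
|(\p_t+V\cdot\nabla)m_j|\lesssim\frac Jt\,m_j,\qquad \nu\frac{|\nabla m_j|^2}{m_j}\le\frac\nu2+C\frac Jt\,m_j .\label{m2}
\end{gather}
\end{lem}

\begin{proof}
We have $c\min(1,z^2)\le\mu\lesssim\min(1,z^2/h^2)$ and $W+\varrho\lesssim(1+z)^{-2}+\delta^2$. Also, $W+\varrho\simeq1$ on $z\le1$. This gives the first part of \eqref{m1}. The second part holds because the values of $J$ at levels $j$ and $j-l$ differ by a factor of at most $1+l$.

By \eqref{conc},
$$|ZW|\lesssim(1+z)^{-1}\sqrt W\lesssim\lambda^{-1}(W+\varrho).$$
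Moreover, $|Z\mu|\lesssim\mu$ and $|Z\varrho|\lesssim\varrho$. So $|Zm_j|\lesssim\lambda^{-1}m_j$ everywhere, and $|Zm_j|\lesssim m_j$ on $z\le1$, with constants independent of $c$. As $|V_2|\lesssim y$, the first part of \eqref{m2} follows.

For the second part, we use $\nu/\delta^2=1/t$ and $\lambda^{-2}\le J$ to obtain
$$\nu\frac{|\nabla m_j|^2}{m_j}\le C_1\frac Jt\,m_j+C_1\nu\,\frac\mu{z^2}\,1_{z\le1},$$
with $C_1$ independent of $c$. By Young's inequality and the choice of $n$,
$$\frac\mu{z^2}\le c+Ch^{-2}\mu^{1-\frac1n}\le2c+C(c)J\mu .$$
Since $\nu\mu\lesssim m_j/t$, it is enough to take $c\le1/(4C_1)$.
\end{proof}

We now fix $t_1\le T$, and set $\langle f\rangle_j^2=\int_0^{t_1}\frac Jt|f(t)|^2dt$ for functions of time. The energy and the dissipation are
$$E_\alpha^2=\|m_j^{1/2}\omega_\alpha\|^2+1_{\alpha_2=0}\|w_\alpha\|^2,\qquad D_\alpha^2=\nu\|m_j^{1/2}\nabla\omega_\alpha\|^2+\nu\|\omega_\alpha\|^2 .$$
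With maxima taken over $|\alpha|\le2j_*$ and time norms over $(0,t_1)$, we put
\begin{gather*}
\cN=\max\langle E_\alpha\rangle_j,\qquad \cD=\max\|D_\alpha\|_{L^2_t},\qquad \cX=\max\|E_\alpha\|_{L^\infty_t}+\cN+\cD,\\
\cR=\max\big(\|r_\alpha\|_{L^2L^2}+\|\chi(\operatorname{curl}r)_\alpha\|_{L^2L^2}\big),\qquad
\cQ=\max\big(\|(w\otimes w)_\alpha\|_{L^2L^2}+\|\chi(w\omega)_\alpha\|_{L^2L^2}\big).
\end{gather*}

When a quantity of level $j-l$ is used at level $j$, the change in $J$, $h$ and $m_j$ costs a fixed power of $1+l$. In the linear terms, this power always comes with a factor $\tau^l$, because
\begin{equation}\label{Mj}
\binom jl\frac{M_j}{M_{j-l}}\,l!^s\le\tau^l\binom jl^{1-s}.
\end{equation}
So all the resulting sums over $l$ converge, and we will not mention this again.

\begin{lem}\label{lem:vel}
For $\tau$ small, we have $\langle\|w_\alpha\|\rangle_j\lesssim\cN$ and $\cQ\lesssim\nu^{-1/2}\cX^2$. Moreover,
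$$\langle\|w_{2,\alpha}/y\|\rangle_j\lesssim\cN\quad\text{if }\alpha_2\ge1,\qquad \langle\|w_{2,j}/y\|\rangle_j\lesssim k\cN\quad\text{if }j<2j_* .$$
\end{lem}

\begin{proof}
Let $\alpha=\alpha'+e_2$. By \eqref{dyw},
$$X^\alpha w=X^{\alpha'}\big(\chi\omega+\chi\p_xw_2,\ -\chi\p_xw_1\big).$$
We expand by the Leibniz rule and obtain, pointwise,
\begin{equation}\label{rec}
|w_\alpha|\le\sum_{l\ge0}(C\tau)^l\,\chi\,\big(|\omega_{\alpha'-le_2}|+|w_{\alpha'-le_2+e_1}|\big).
\end{equation}
For $w_{2,\alpha}$ the vorticity term is absent. Recall that $\chi\le\frac12$ and $\chi\lesssim m_j^{1/2}$. Taking the maximum over $\alpha$ in \eqref{rec}, we can absorb the last term for $\tau$ small. This gives the first bound.

The bounds on $w_2/y$ follow from \eqref{rec} and $\chi\le y$ when $\alpha_2\ge1$, and from Hardy's inequality when $\alpha_2=0$.

By Ladyzhenskaya's inequality, $w_j$ and $\chi\omega_\alpha$ are bounded in $L^4L^4$ by $C\nu^{-1/4}\cX$. By \eqref{rec}, so are all the $w_\alpha$. The bound on $\cQ$ now follows from $\binom jlM_j\le\binom jl^{1-s}M_lM_{j-l}$ and \eqref{comb}.
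\end{proof}

\subsection{Boundary layer part}

Let $\|\cdot\|_{[z_1,z_2]}$ be the $L^2(dx\,dy)$ norm over $\{z_1\le z\le z_2\}$. We define
$$\cS=\max_{j\le2j_*}2^{-(j-j_*)_+}\big\langle h^{-1/2}\|w_{1,j}\|_{[0,5h]}\big\rangle_j .$$
The kinetic energy only bounds this quantity with the loss of a factor $h^{-1/2}$. The next lemma removes the loss. It replaces the estimate on the boundary layer profile in \cite{GIM}.

\begin{lem}\label{lem:BL}
For $T$ small, $\cS\lesssim\cN+\nu^{-3/4}(\cR+\cQ)$.
\end{lem}

\begin{proof}
If $j>2j_*-4$, then $2^{-(j-j_*)_+}h^{-1/2}\lesssim1$ and there is nothing to prove. Let $j\le2j_*-4$. We write $w,\omega,r,E$ for $w_j,\omega_j,r_j,E_{(j,0)}$.

\emph{Step 1: The region $h\le z\le5h$.} Let $\mathfrak h$ be the Fourier multiplier in $x$ with symbol $i\operatorname{sgn}$, and let $w^\pm=w_1\pm\mathfrak hw_2$. By \eqref{dyw},
$$\p_yw^\pm\mp|\p_x|w^\pm=\omega .$$
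So for $y<y'$, with norms in $L^2_x$,
$$\|w^+(y)\|\le\|w^+(y')\|+\int_y^{y'}\|\omega\|,\qquad \|w^-(y')\|\le\|w^-(y)\|+\int_y^{y'}\|\omega\| .$$
By \eqref{m1}, $\delta\|\omega\|_{[h,6]}\lesssim E$. Averaging the first inequality over $y'\in[5H,5H+\delta]$ gives $\|w^+(y)\|\lesssim\delta^{-1/2}E$ on $[H,5H]$. We use the second inequality from $y=H$, where $w^-=w^+-2\mathfrak hw_2$ and $w_2=-\int_0^H\p_xw_1$. We obtain
\begin{equation}\label{ann}
h^{-1/2}\|w_1\|_{[h,5h]}\lesssim E+h^{-1/2}H\|\p_xw_1\|_{[0,h]} .
\end{equation}

\emph{Step 2: The region $z\le h$.} Let $\Sigma$ be $M_j\p_x^j$ applied to the tensor $V\otimes w+w\otimes V+w\otimes w$, formed with the undifferentiated $w$. The vorticity equation reads
$$\Big(\p_t+\frac{KJ}t-\nu\p_y^2\Big)\omega=\p_y^2\Xi_0+\p_y\Xi_1+\Xi_2,$$
where
$$\Xi_0=-\Sigma_{12},\qquad \Xi_1=\p_x(\Sigma_{22}-\Sigma_{11})+\nu\p_x^2w_1-r_1,\qquad \Xi_2=\p_x^2\Sigma_{12}-\nu\p_x^3w_2+\p_xr_2 .$$
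Let $\vartheta$ be a smooth function of $z/h$, equal to $1$ for $z\le h$ and to $0$ for $z\ge2h$. We introduce the double primitive
$$Q=\int_y^\infty\!\!\int_{y'}^\infty\vartheta\omega .$$
Integrating by parts, we find
\begin{equation}\label{Qy}
Q_y=\vartheta w_1+q,\qquad q=\int_y^\infty(\vartheta_yw_1+\vartheta\,\p_xw_2).
\end{equation}
In particular, the no-slip condition gives $Q_y=q$ at $y=0$. Moreover,
$$H^{1/2}\sup_y\|q\|_{L^2_x}\lesssim\Gamma:=\|w_1\|_{[h,2h]}+H\|\p_xw_2\|_{[0,2h]} .$$

The function $Q$ solves $(\p_t+\frac{KJ}t-\nu\p_y^2)Q=\mathcal G$, where $\mathcal G$ vanishes for $z\ge2h$ and
$$\mathcal G_{yy}=\vartheta(\p_y^2\Xi_0+\p_y\Xi_1+\Xi_2)+\vartheta_t\omega-2\nu\vartheta_y\omega_y-\nu\vartheta_{yy}\omega .$$
Each integration in $y$ gains a factor $H$, each $y$-derivative of $\vartheta$ costs $H^{-1}$, and $|\vartheta_t|\lesssim1/t\le\nu/H^2$. Therefore
$$\|\mathcal G\|\lesssim\sum_{i=0}^2H^i\|\Xi_i\|_{[0,2h]}+\nu\|\omega\|_{[h,2h]} .$$
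We test the equation with $Q$, and use $\|Q\|+H^{1/2}\|Q|_{y=0}\|_{L^2_x}\lesssim H\|Q_y\|$. This gives
$$\frac d{dt}\|Q\|^2+\frac{2KJ}t\|Q\|^2+\nu\|Q_y\|^2\lesssim\nu\Gamma^2+\frac{H^2}\nu\|\mathcal G\|^2 .$$
We multiply by $J/(\nu th)$, whose logarithmic derivative is at most $2/t$, and integrate in time. We then use \eqref{Qy} and $H\|\omega\|_{[h,2h]}\lesssim hE$. The result is
\begin{equation}\label{sub}
\big\langle h^{-1/2}\|w_1\|_{[0,h]}\big\rangle_j\lesssim\cN+\big\langle h^{-1/2}\Gamma\big\rangle_j+\sum_{i=0}^2\Big\langle h^{-1/2}\frac{H^{i+1}}\nu\|\Xi_i\|_{[0,2h]}\Big\rangle_j .
\end{equation}

\emph{Step 3: The source terms.} We say that $f$ has size $\beta=\beta(t)$ if
$$2^{-(j-j_*)_+}\big\langle h^{-1/2}\beta^{-1}\|f\|_{[0,2h]}\big\rangle_j\lesssim\cS .$$
The region $\{z\le2h\}$ of level $j$ is contained in the region $\{z\le5h\}$ of each level up to $j+4$. Hence $\p_x^iw_1$ has size $k^i$ for $i\le4$, and $\p_x^iw_2$ has size $k^{i+1}H$ for $i\le3$.

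Let $v=th+H$. By \eqref{bg} and the no-slip condition, we have on $z\le2h$
$$|\p_x^lV_1|\lesssim l!^s\,v,\qquad |\p_x^lV_2|\lesssim(l+1)!^sHv .$$
So for $i\le2$, the linear part of $\p_x^i\Sigma$ has size $k^iv$, and that of $\p_x^i\Sigma_{12}$ has size $k^{i+1}Hv$.

By \eqref{num}, the linear terms in the last sum of \eqref{sub} thus have size
$$\frac{kH^2v}\nu+(kH)^2=t^2kh^3+th^2kH+(kH)^2\lesssim T^{\frac32-s}.$$
The last terms in \eqref{ann} and in $\Gamma$ are of size at most $kH\lesssim T^{\frac32-s}$ as well. The terms involving $r$ or $w\otimes w$ contribute at most $C\nu^{-3/4}(\cR+\cQ)$, because $kH\lesssim1$ and $\frac H\nu(\frac J{th})^{1/2}\lesssim\nu^{-3/4}$.

Adding \eqref{ann} and \eqref{sub}, and taking the maximum over $j$, we arrive at
$$\cS\lesssim\cN+T^{\frac32-s}\cS+\nu^{-3/4}(\cR+\cQ).$$
The lemma follows for $T$ small.
\end{proof}

\subsection{Hydrostatic part}

\begin{lem}\label{lem:H}
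One can fix $\tau$ so that, for all $|\alpha|\le2j_*$,
$$\frac12E_\alpha(t_1)^2+K\langle E_\alpha\rangle_j^2+\frac12\|D_\alpha\|_{L^2_t}^2\le\frac18\cD^2+C\big(\cN^2+\cS^2\big)+C\nu^{-3/2}(\cR+\cQ)^2 .$$
\end{lem}

\begin{proof}
We apply $M_jX^\alpha$ to the vorticity equation
$$\p_t\omega+V\cdot\nabla\omega+w\cdot\nabla\Omega-\nu\Delta\omega=-\operatorname{curl}r-\nabla\cdot(w\omega),$$
and test with $m_j\omega_\alpha$. If $\alpha_2=0$, we also apply $M_j\p_x^j$ to \eqref{eqw}, test with $w_j$, and add the two identities. There is no boundary term, since $m_j$ and $w_j$ vanish at the wall.

The time derivatives produce $\frac12\frac d{dt}E_\alpha^2+\frac{KJ}tE_\alpha^2$. We call a term \emph{admissible} if its time integral is $O(\cN^2)$. By Lemma \ref{lem:vel}, this holds for products of $E_\beta$'s and $\|w_\beta\|$'s with a coefficient $O(J/t)$. Recall that $j+1$ and $\lambda^{-1}$ are at most $J/t$.

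\emph{Step 1: Diffusion and sources.} By \eqref{m2},
$$\nu\iint\nabla\omega_\alpha\cdot\nabla(m_j\omega_\alpha)\ge\frac\nu2\|m_j^{1/2}\nabla\omega_\alpha\|^2-\frac\nu4\|\omega_\alpha\|^2-C\frac JtE_\alpha^2 .$$
If $\alpha_2=0$, the velocity equation supplies the dissipation $\nu\|\nabla w_j\|^2=\nu\|\omega_\alpha\|^2$. If $\alpha_2\ge1$, then $|\omega_\alpha|\le\tau\chi|\p_y\omega_{\alpha-e_2}|$, so that $\nu\|\omega_\alpha\|^2\lesssim\tau^2D^2_{\alpha-e_2}$. In both cases we recover $\frac12D_\alpha^2$ on the left side.

We also note that
\begin{equation}\label{test}
\sqrt\nu\,\big\|m_j^{-1/2}\nabla(c_lm_j\omega_\alpha)\big\|\lesssim D_\alpha+(J/t)^{1/2}E_\alpha .
\end{equation}
We compute the commutator of $X^\alpha$ with $\nu\p_y^2$ by applying \eqref{commy} twice, and we integrate by parts once. By \eqref{test}, it contributes at most $C\tau\cD(\cD+\cN)$. The constants in this step do not depend on $\tau$. We fix $\tau$ so that the multiples of $\cD^2$ met so far add up to at most $\frac1{16}\cD^2$.

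For the nonlinear terms, we integrate the divergence by parts, using \eqref{commy} and \eqref{test}. Since $m_j^{1/2}\lesssim\chi/h\lesssim\nu^{-1/4}\chi$, all the sources together contribute at most $C\nu^{-3/4}(\cR+\cQ)(\cD+\cN)$. Young's inequality puts this in the required form.

\emph{Step 2: Transport.} We write $V\cdot\nabla=V_1X_1+(V_2/\chi)X_2$. The term in which $\p_t+V\cdot\nabla$ falls on $m_j$ is admissible by \eqref{m2}. In the commutator with $X^\alpha$, a derivative of order $l\ge1$ of the coefficients multiplies a quantity of level $j-l+1$. By \eqref{Mj} and \eqref{comb}, its coefficient is $O(j\tau^{l})$. So the commutators are admissible, in both equations.

\emph{Step 3: Stretching, lower order terms.} In the velocity equation, \eqref{bg} shows that the only unbounded entry of $\nabla V$ is $\frac t\delta\sigma\Phi_z$. We have $\frac t\delta|\p_x^l(\sigma\Phi_z)|\lesssim t\,l!^s/y$. For $l\ge1$, Lemma \ref{lem:vel} and \eqref{comb} give a coefficient $O(tj)$, which is admissible. We are left with
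$$I_1=\iint\frac t\delta\,\sigma\Phi_z\,w_{1,j}\,w_{2,j}.$$

In the vorticity equation, \eqref{m1} gives $m_j^{1/2}\lesssim1$ and $m_j^{1/2}\delta^{-1}(1+z)^{-2}\lesssim\lambda^{-1}$. So all the terms of $\nabla\Omega$ in \eqref{bg} give admissible contributions, except possibly $-\frac t{\delta^2}\sigma W$.

For this last term, let $|\beta|=l$. Then
$$\frac t{\delta^2}\,m_j^{1/2}\,\big|X^\beta(\sigma W)\,X^{\alpha-\beta}w_2\big|\lesssim t\,\frac{|X^{\alpha-\beta}w_2|}y\times\begin{cases}1,&l\le1,\\ l!^s\lambda^{-1},&l\ge2.\end{cases}$$
For $l\le1$ we have used $z|X^\beta(\sigma W)|\lesssim\sqrt W$, which follows from \eqref{conc}. By Lemma \ref{lem:vel} and \eqref{comb}, the resulting coefficients are as follows.
\begin{itemize}
\item For $l\ge2$, the coefficient is $O(tj^{2-s}\lambda^{-1})=O(j+1)$.
\item For $l=1$, it is $O(tj)$.
\item For $l=0$ and $\alpha_2\ge1$, it is $O(t)$.
\end{itemize}
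All are admissible. Hence the proof is complete when $\alpha_2\ge1$. When $\alpha_2=0$, we are left with $I_1$ and with
$$I_2=-\iint B\,\frac W{W+\varrho}\,w_{2,j}\,\omega_j,\qquad B:=t\sigma(\Phi_*-\Phi)\mu .$$

\emph{Step 4: The cancellation.} If $j\ge j_*$, then $|I_1|+|I_2|\lesssim\frac t\delta E_\alpha^2$ and $\frac t\delta\le\nu^{-1/2}\le j$. So both terms are admissible.

Now let $j<j_*$. Replacing $\frac W{W+\varrho}$ by $1$ in $I_2$ creates an error bounded by
$$C\,\frac t\delta\,\|\varrho^{1/2}w_{2,j}\|\,E_\alpha\lesssim\big(t\lambda\|\p_xw_{1,j}\|+t\|w_{2,j}\|\big)E_\alpha,$$
where we have used Hardy's inequality. This error is admissible, because $t\lambda k\le J/t$.

We then apply \eqref{cancel}. As $B_x$ is bounded, we obtain, up to admissible terms,
$$I_1+I_2=\iint\big(t\sigma\p_y\Phi+B_y\big)w_{1,j}w_{2,j}=\iint\p_y\big[t\sigma(\Phi_*-\Phi)(\mu-1)\big]\,w_{1,j}w_{2,j}.$$
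The last integrand is supported in $z\le h$, where the derivative of the bracket is $O(t/H)$. Since $\|w_{2,j}\|_{[0,h]}\le H\|\p_xw_{1,j}\|_{[0,h]}$, the integral is at most
$$Ct\,\|w_{1,j}\|_{[0,h]}\|\p_xw_{1,j}\|_{[0,h]}\lesssim thk\cdot h^{-1/2}\|w_{1,j}\|_{[0,h]}\cdot h^{-1/2}\|w_{1,j+1}\|_{[0,h]} .$$
By \eqref{num}, $thk\le J/t$. As $j+1\le j_*$, the time integral of this term is $O(\cS^2)$. The lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm}}\label{sec:end}

\begin{proof}[Proof of Proposition \ref{pro:S}]
We insert Lemma \ref{lem:BL} in Lemma \ref{lem:H} and take the maximum over $\alpha$. This gives
$$K\cN^2+\cD^2\le C\cN^2+C\nu^{-3/2}(\cR+\cQ)^2,$$
where $C$ depends neither on $K$ nor on $N$. We fix $K\ge2C+2$, then $N\ge2K+8$, and then $T$. Using Lemma \ref{lem:H} once more for the supremum in time, and Lemma \ref{lem:vel} for $\cQ$, we obtain
$$\cX\le C\nu^{-3/4}\cR+C\nu^{-5/4}\cX^2 .$$
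By Proposition \ref{pro:V}, and since $t^{-K}\delta^{N-1}\le\nu^{(N-1)/2}$, we have $\cR\le C_N\nu^{N/2}$. The quantity $\cX$ is continuous in $t_1$ and vanishes for small $t_1$. For $\nu$ small, a continuity argument therefore gives $\cX\le C\nu^{N/2-3/4}$ at $t_1=T$. In particular,
$$\sum_{j\le1}\|\p_x^jw\|_{L^\infty L^2}+\|\p_x^j\nabla w\|_{L^2L^2}\le C\epsilon,\qquad \epsilon:=\nu^{\frac N2-2}.$$

It remains to bound $w$ in $L^\infty$. Let $\mathcal Y=\sum_{j\le1}\|\p_x^jw\|_{L^\infty H^1}$. It controls $\|w\|_{L^\infty}$, as well as the $L^\infty_t(H^1_xL^\infty_y)$ norm of $w$. We view \eqref{eqw} as a Stokes system with source
$$f=-r-V\cdot\nabla w-w\cdot\nabla V-w\cdot\nabla w .$$
Testing with $\p_t\p_x^jw$ gives $\sqrt\nu\,\|\nabla\p_x^jw\|_{L^\infty L^2}\le\|\p_x^jf\|_{L^2L^2}$. As $|\nabla V|+|\p_x\nabla V|\lesssim\nu^{-1/2}$, we find
$$\mathcal Y\le C\nu^{-1}\epsilon+C\nu^{-1/2}\epsilon\,\mathcal Y .$$
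Hence $\mathcal Y\le C\nu^{N/2-3}$ for $\nu$ small.

Finally, we remove the cut-off on $r$. For fixed $\nu$, the gradient of $V$ is bounded. By the usual $L^2$ stability estimate for the two-dimensional Navier-Stokes equations, the solutions with cut-off converge in $L^\infty L^2$ to $u^\nu-V$. The bounds pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Let $a$ be given by Proposition \ref{pro:P}. Let $V$ be given by Proposition \ref{pro:V}, with $N\ge8$ as in Proposition \ref{pro:S}. By \eqref{structure},
$$\|V-u^E-ae_1\|_{L^2\cap L^\infty}\le C\sqrt\nu,\qquad \|a\|_{L^2(dx\,dy)}\le Ct\,\delta^{1/2}\le C\nu^{1/4}.$$
By Proposition \ref{pro:S}, $\|u^\nu-V\|_{L^2\cap L^\infty}\le C\nu$. The two estimates of the theorem follow.
\end{proof}

\end{document}
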